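# The conjugacy problem in Out(Fₙ) and the isomorphism problem for free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the conjugacy problem is decidable in $\mathrm{Out}(F_n)$ and in $\mathrm{Aut}(F_n)$, with no restriction on the rank or on the automorphisms. We also solve the isomorphism problem and the Whitehead problem for the groups $F_n\rtimes\mathbb Z$.

## 1. Introduction

Francaviglia and Martino [FM] used level sets of the displacement function on Outer space to decide conjugacy of irreducible elements of $\mathrm{Out}(F_n)$, and expressed the hope of going beyond the irreducible case. We solve the general problem, by a different method.

**Theorem A.** *There is an algorithm which, given $n$ and two elements of $\mathrm{Out}(F_n)$, decides whether they are conjugate. The same holds for $\mathrm{Aut}(F_n)$.*

**Theorem B.** *There is an algorithm which decides whether two given groups $F_n\rtimes_\Phi\mathbb Z$ and $F_m\rtimes_\Psi\mathbb Z$ are isomorphic.*

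Both follow from one statement. A *fibred group* is a group $G$ with a nonzero homomorphism $\chi:G\to\mathbb Z$ whose kernel $F$, the *fibre*, is free of finite rank. An isomorphism $\alpha:G\to G'$ of fibred groups is *graded* if $\chi'\alpha=\chi$. Conjugacy of tuples means simultaneous conjugacy.

**Theorem C.** *Given fibred groups $G,G'$ and finite tuples $S_1,\dots,S_k$ in $G$ and $S'_1,\dots,S'_k$ in $G'$, one can decide whether there is an isomorphism $\alpha:G\to G'$ with $\alpha(S_i)$ conjugate to $S'_i$ for every $i$. One can also decide whether there is a graded one.*

Theorem B is the case $k=0$, and the Whitehead problem is the case $G=G'$. For Theorem A, let $G=F_n\rtimes_\Phi\langle t\rangle$ and $G'=F_n\rtimes_{\Phi'}\langle t'\rangle$, with $\chi(t)=\chi'(t')=1$. The outer classes of $\Phi$ and $\Phi'$ are conjugate exactly when there is a graded isomorphism $G\to G'$. The automorphisms themselves are conjugate exactly when there is one sending $t$ to a conjugate of $t'$.

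### Previous results

The conjugacy problem in $\mathrm{Out}(F_n)$ is Question 27 of Bridson and Vogtmann [BV], who mention an unpublished outline by Lustig. It was known to be decidable in the following cases:

- finite-order elements [Khr];
- irreducible elements [Sel, Los, Lus, FM];
- Dehn twists and their roots [CL, KLV];
- atoroidal elements [Dah];
- unipotent polynomially growing elements [FH3];
- all elements in rank at most three [DFMT];
- elements whose polynomially growing parts are unipotent linear [DT2] or of finite order [Bar].

The last item uses Dahmani and Touikan's reduction to several problems about polynomially growing mapping tori [DT1]. Andrew, Guerch, Horbez and Wade [AGHW] recently proved that all centralisers in $\mathrm{Out}(F_n)$ are of type VF. They record the general conjugacy problem as open.

### Method

Following Sela, Dahmani and Touikan, we work with mapping tori and their canonical splittings. There are two new ingredients.

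The first treats polynomial growth. We strengthen the Whitehead problem by allowing unknown integer exponents, and compute the set of *all* exponents for which a solution exists (Theorem 4.1). Integer twisting parameters already occur in [CL, KLV, DT2, FH3]. Our formulation is preserved when a problem is cut along the canonical splitting. This permits an induction on the degree of growth, with no unipotence hypothesis.

The second treats exponential growth. We make the Bestvina–Paulin limiting argument effective, using compactness and linear programming (Proposition 5.3). This certifies that a subgroup is rigid and lists its possible images under isomorphisms. It needs only generators of the subgroup, and uses neither equations in groups nor Dehn fillings.

The algorithms contain unbounded searches that are proved to terminate. We claim no complexity bound.

## 2. Preliminaries

### 2.1 Fibred groups

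A fibred group is given as $F\rtimes_\Phi\langle t\rangle$ together with the positive integer $\chi(t)$. Its *monodromy* $\phi$ is the outer class of $\Phi$. It is torsion-free and finitely presented, with solvable word problem.

A subgroup $H$ is *fibred* if $\chi(H)\neq0$ and $H\cap F$ is finitely generated. It is described by a basis of $H\cap F$ and one further generator. Such descriptions can be enumerated, and membership in $H$ is decidable by Stallings folding. Given generators of a fibred subgroup, we can find a description by search.

We call $G$ *polynomial of degree $d$* if $d\geq0$ is the least integer such that the cyclic length of $\Phi^j(g)$ is $O(j^d)$ for every $g\in F$. Degree $0$ means that $\phi$ has finite order. This is decidable, and it implies that $G$ has nontrivial centre. Finitely generated subgroups of $F$ are quasiconvex, so the growth of an element is the same in every fibred subgroup containing it.

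To prove both parts of Theorem C together, we set either $\psi=\chi$ for all fibred groups, or $\psi=0$ for all of them. An isomorphism is *admissible* if $\psi'\alpha=\psi$.

Trees are simplicial, with actions without inversions, unless they are called $\mathbb R$-trees.

**Lemma 2.1.** *Let a fibred group $G$ act minimally on a tree, and suppose that $F$ does not fix the tree pointwise. Then $\chi$ is nonzero on every edge stabiliser. If $F\cap G_\varepsilon$ is finitely generated for all edges $\varepsilon$ at a vertex $v$, then $G_v$ is fibred.*

*Proof.* Since $F$ is normal, it fixes no point, and its minimal subtree is the whole tree. As $F$ is finitely generated, it acts cocompactly. Thus each $G$-orbit of edges is a finite union of $F$-orbits, which gives the first claim. For the second, a vertex group in a finite splitting of a finitely generated group is finitely generated relative to its incident edge groups. ∎

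### 2.2 Graphs of groups

A graph of groups $\mathbb G$ has monomorphisms $\iota_\varepsilon:G_\varepsilon=G_{\bar\varepsilon}\to G_{o(\varepsilon)}$. Its fundamental groupoid has relations $\iota_\varepsilon(u)\,\varepsilon=\varepsilon\,\iota_{\bar\varepsilon}(u)$. We call its elements *paths*. Vertices of the Bass–Serre tree are cosets $\pi G_v$, where $\pi$ is a path from the base vertex to $v$.

An isomorphism $\beta:\mathbb G\to\mathbb G'$ consists of an identification of the underlying graphs, isomorphisms $\beta_v$ and $\beta_\varepsilon=\beta_{\bar\varepsilon}$, and elements $c_\varepsilon\in G'_{o(\varepsilon)}$, such that

$$\beta_{o(\varepsilon)}(\iota_\varepsilon u)=c_\varepsilon\,\iota'_\varepsilon(\beta_\varepsilon u)\,c_\varepsilon^{-1}.\tag{2.1}$$

It acts on paths by $\beta(\varepsilon)=c_\varepsilon\varepsilon c_{\bar\varepsilon}^{-1}$. We may change $\beta_\varepsilon$ by an inner automorphism without changing this action, by adjusting $c_\varepsilon$ and $c_{\bar\varepsilon}$.

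By [Bas], the pairs consisting of a group isomorphism $\alpha$ and an $\alpha$-equivariant isomorphism $\hat\alpha$ of Bass–Serre trees are those of the form

$$\alpha(g)=b\,\beta(g)\,b^{-1},\qquad \hat\alpha(\pi G_v)=b\,\beta(\pi)\,G'_v.\tag{2.2}$$

Here $b$ is a path in $\mathbb G'$ from its base vertex to the image of the base vertex of $\mathbb G$.

Extend $\psi,\psi'$ to homomorphisms on the groupoids. Then $\alpha$ is admissible if and only if every $\beta_v$ is admissible and

$$\sum_{\varepsilon\in C}\bigl(\psi'(c_\varepsilon)+\psi'(\varepsilon)-\psi'(c_{\bar\varepsilon})-\psi(\varepsilon)\bigr)=0\tag{2.3}$$

for each $C$ in a basis of cycles of the graph.

**Lemma 2.2.** *Let $G$ be finitely presented with solvable word problem. One can enumerate its finite splittings with finitely generated vertex and edge groups, these groups being given by generators in $G$.*

*Proof.* Enumerate the following data: a finite graph with a maximal tree; vertex generators and stable letters in $G$; edge generators written as words at both ends, satisfying the edge relations in $G$; and finitely many true relations among the generators at each vertex.

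The data define a finitely presented group $\widehat G$ and maps $\widehat G\twoheadrightarrow\pi_1\mathbb G\to G$, where $\mathbb G$ is the graph of the generated subgroups. Output the data when an inverse of the composite is found. Both maps are then isomorphisms. Every splitting occurs, because $G$ is finitely presented. ∎

### 2.3 Quoted results

**(Q1)** [DG, Theorem 4] Given hyperbolic groups, possibly with torsion, and finite lists of finite tuples in them, one can decide whether some isomorphism sends each tuple to a conjugate of the corresponding tuple. One can compute generators of the group of automorphisms preserving the conjugacy class of each tuple. Generators of the centraliser of a finite set are also computable, by the proof of [BH, III.Γ.4.15].

**(Q2)** [BMMV] Conjugacy of elements in a given fibred group is decidable.

**(Q3)** [Mac] Isomorphic polynomial fibred groups have the same degree.

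**(Q4)** [FH2] One can compute a completely split train track map $f:\Gamma\to\Gamma$ representing a positive power $\phi^m$. The growth is polynomial exactly when $f$ has no exponentially growing stratum. In that case the following hold ([FH1, §4]; see also [HM, Part I]).

- All vertices are fixed and have valence at least two. The edges are ordered so that each edge $E$ is fixed or satisfies $f(E)=E\cdot u_E$. Here $u_E$ is a nontrivial completely split closed path in lower edges.
- An edge is *linear* if $u_E$ is a Nielsen path, that is, a path fixed by $f$ after tightening. Then $u_E$ is a power of a root-free closed Nielsen path $w_E$.
- Periodic Nielsen paths are Nielsen paths. Those joining vertices are concatenations of fixed edges and paths $Ew_E^j\bar E$ with $E$ linear.
- Every edge path or circuit has a *completely split* iterate. This is a concatenation of terms between which no cancellation occurs under iteration. Each term is a single edge, or a path in fixed and linear edges that is a Nielsen path or grows linearly.

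**(Q5)** [DL, Gho], following Gautero–Lustig. A non-polynomial fibred group is hyperbolic relative to a finite, possibly empty, family of non-cyclic polynomial fibred subgroups.

For the last two results, let $G$ be torsion-free and hyperbolic relative to a finite family $\mathcal P$ of finitely generated proper subgroups. Let $\mathcal H$ be another finite family of finitely generated subgroups. A subgroup is *elementary* if it is cyclic or conjugate into a member of $\mathcal P$. An action is *relative to* a family if every member fixes a point.

**(Q6)** [GL2, §3] If $G$ is one-ended, it has a minimal bipartite JSJ tree $J$ relative to $\mathcal P\cup\mathcal H$, with finitely generated vertex and edge stabilisers.

- Its *white* vertices have pairwise distinct maximal elementary stabilisers.
- Its *black* vertices have non-elementary stabilisers. These are hyperbolic relative to their nontrivial intersections with conjugates of members of $\mathcal P$.
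- Each black stabiliser is either a hyperbolic surface group with cyclic incident edge groups, or elliptic in every splitting over elementary subgroups relative to $\mathcal P\cup\mathcal H$.

**(Q7)** [GL2, Corollary 9.10] If $G$ acts on an $\mathbb R$-tree relative to $\mathcal P\cup\mathcal H$, with elementary arc stabilisers and no global fixed point, then it splits nontrivially over an elementary subgroup relative to $\mathcal P\cup\mathcal H$.

## 3. Canonical trees for polynomial groups

The trees in this section are variants of the trees of cylinders of [GL1]. Such trees appear in [AM, DT2] for linear growth and in [AGHW] in general, and the underlying splittings go back to [CL, Mac]. We give a construction because we need to compute them.

**Proposition 3.1.** *To every polynomial fibred group $G$ of degree $d\geq1$ one can associate a cocompact $G$-tree $T$, and to every nontrivial elliptic element $a$ a vertex $\operatorname{ctr}(a)$ fixed by $a$, with the following properties.*

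1. *Vertex stabilisers are fibred of degree less than $d$. Edge stabilisers are fibred, with fibre of rank at most one. No nontrivial element fixes a segment of length five.*
2. *Every isomorphism $\alpha:G\to G'$ of such groups induces an $\alpha$-equivariant isomorphism $\hat\alpha:T\to T'$ with $\hat\alpha(\operatorname{ctr}a)=\operatorname{ctr}(\alpha a)$. Also $\operatorname{ctr}(gag^{-1})=g\operatorname{ctr}(a)$.*
3. *The quotient graph of groups and the map $\operatorname{ctr}$ are computable.*
4. *For edges $\varepsilon$ of $T$ and $\varepsilon'$ of $T'$, one can compute a finite set of isomorphisms $G_\varepsilon\to G'_{\varepsilon'}$ containing, up to inner automorphisms, the restriction of every $\alpha$ with $\hat\alpha(\varepsilon)=\varepsilon'$.*

*Proof.* We may assume that $\chi$ is onto. Take $f$ and $m$ from (Q4), and put $G_0=\chi^{-1}(m\mathbb Z)$. By induction on the order of the edges, each edge grows polynomially with a computable integer degree. Fixed edges have degree $0$. For other edges the degree exceeds that of $u_E$ by one. In particular, an edge that is neither fixed nor linear has degree at least two.

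**Case I: some edge has degree at least two.**

*Construction.* Call the edges of largest degree *top edges*. A top edge in a completely split path is a term, so no top edge occurs in any $u_E$. Hence $G_0$ acts on the tree $T_0$ obtained from $\widetilde\Gamma$ by collapsing all other edges. In particular, iteration preserves the number of top edges in a circuit. Passing to a completely split iterate, we see that a circuit has the largest degree exactly when it crosses a top edge. That degree is therefore $d$, and $d\geq2$.

Orient top edges so that $f(E)=Eu_E$. The $G_0$-stabiliser of an edge of $T_0$ is generated by the lift of $f$ fixing its initial vertex in $\widetilde\Gamma$. So two edges have commensurable stabilisers exactly when these initial vertices are joined by a lift of a Nielsen path. Such a path contains no top edge. Thus each commensurability class of edges is a star whose edges share an initial vertex in $T_0$. We call the star a *cylinder*, and this vertex its *apex*.

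Let $V$ be the set of vertices $x$ of $T_0$ with $F_x\neq1$. The terminal vertex of every edge is in $V$, since $u_E$ is nontrivial. A vertex outside $V$ has cyclic stabiliser and valence at least two, and lies in only one cylinder. So every cylinder contains at least two vertices of $V$. Replacing each cylinder by the cone on these vertices gives a bipartite tree $B$.

The groups $F_x$, for $x\in V$, are the maximal subgroups of $F$ all of whose elements have degree less than $d$. Hence $G$ permutes them. Their normalisers $G_x$ are non-cyclic fibred subgroups of degree less than $d$, with cyclic pairwise intersections. Cylinders correspond to the commensurability classes $Y$ of infinite cyclic subgroups that have representatives in at least two of the $G_x$. The tree $B$ is the incidence graph of these groups and classes. Thus $G$ acts on $B$.

An edge $(x,Y)$ of $B$ has infinite cyclic stabiliser, except possibly when $x$ is the apex of $Y$. Define $T$ by collapsing the edges with non-cyclic stabiliser. At most one edge at each $Y$ is collapsed, so the vertex stabilisers of $T$ are the $G_x$ and infinite cyclic groups. The tree is cocompact and has no leaves, so it is minimal.

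If $a\neq1$ fixes an edge $(x,Y)$ of $T$, then $\langle a\rangle\in Y$. So all edges fixed by $a$ contain the image of $Y$. This proves (1). Let $\operatorname{ctr}(a)$ be that image if $a$ fixes an edge, and the unique fixed vertex otherwise.

*Naturality.* Let $\alpha:G\to G'$ be an isomorphism. By (Q3), $G'$ has degree $d$. Apply Lemma 2.1 to the action of $G'$ on $T$ through $\alpha^{-1}$. It shows that $\alpha(G_x)$ is fibred in $G'$. By (Q3) its degree is less than $d$. Its fibre is nontrivial, so it lies in a unique $F'_{x'}$, and $\alpha(G_x)\leq G'_{x'}$. Applying the same argument to $\alpha^{-1}$ gives equality. Since $B$, $T$ and $\operatorname{ctr}$ are determined by the family of the $G_x$, (2) follows. Statement (4) is immediate for cyclic groups.

*Computation.* Let $\Gamma_{\rm fix}$ consist of all vertices and fixed edges. By (Q4), the $G_0$-orbits of cylinders correspond to the components $N$ of $\Gamma_{\rm fix}$ containing the initial vertex of a top edge. The $F$-stabiliser of the cylinder is the group of closed Nielsen paths at a vertex of $N$. It is trivial exactly when $N$ is a tree containing no initial vertex of a linear edge. To obtain $T$ from $T_0$, take each cylinder with trivial $F$-stabiliser and apex in $V$, and fold together the initial halves of its edges. So $T$ is known as a $G_0$-tree, with each edge $(x,Y)$ oriented away from $Y$.

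This action has only one extension to $G$. Indeed, the two automorphisms of $T$ assigned to an element by two extensions differ by an automorphism commuting with $G_0$. That automorphism fixes every vertex with non-cyclic stabiliser, so it is trivial. We can therefore find $T$ as a $G$-tree by search. Enumerate splittings of $G$ with fibred vertex and edge groups, restrict them to $G_0$, and look for an equivariant isomorphism with the known tree.

To compute $\operatorname{ctr}(a)$, find a fixed vertex $v$ and test whether $a$ is conjugate in $G_v$ into an incident edge group. As $\chi$ is injective on each edge group, this reduces to finitely many instances of (Q2).

**Case II: all edges are fixed or linear.**

Now $d=1$. We look for a cocompact bipartite tree with the following properties.

- **(L1)** Black stabilisers are fibred of degree $0$, with non-abelian fibre. White stabilisers and edge stabilisers are fibred, with infinite cyclic fibre.
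- **(L2)** The fibres of the stabilisers of distinct white vertices intersect trivially.
- **(L3)** Each white vertex has at least two neighbours. The centres $Z_v$ of the stabilisers of distinct neighbours $v$ intersect trivially.

*Consequences of (L1)–(L3).* White vertices have finite valence. For black $v$, the group $Z_v$ is infinite cyclic and centralises the fibre of each incident edge group. By (L2) it fixes all edges at $v$. Also by (L2), the stabiliser of two distinct edges at $v$ has trivial fibre, so it is a cyclic group containing $Z_v$. A segment of length five has two interior black vertices with a common neighbour. By (L3) its pointwise stabiliser is trivial. This gives (1).

Suppose that a subgroup is not virtually abelian and has a central element $z\neq1$. If $z$ were hyperbolic, the subgroup would act faithfully on its axis, which is impossible. So it preserves the bounded fixed tree of $z$, and fixes a black vertex. Hence the black stabilisers are exactly the maximal subgroups of this kind. White vertices correspond to the commensurability classes of subgroups $\mathbb Z^2$ lying in two black stabilisers, and adjacency is virtual containment. So the tree is determined by the abstract group.

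At most one $Z_v$ contains a nontrivial power of a given element $a$. Otherwise a power of $a$ would fix the segment between two black vertices, together with all edges at its ends, contrary to (L3). If there is such a $v$, put $\operatorname{ctr}(a)=v$. By uniqueness, $a$ fixes it. If there is none, then $a$ fixes at most one white vertex. Let $\operatorname{ctr}(a)$ be this white vertex if it exists, and the unique fixed vertex otherwise. This gives (2).

To compute $\operatorname{ctr}(a)$, find a fixed vertex. If it is a black vertex $v$, test whether $a$ is conjugate in $G_v$ into an incident edge group. This is decidable, because the edge groups contain $Z_v$ and $G_v/Z_v$ is virtually free. We find either that $v$ is the only fixed vertex, or a fixed white vertex $w$. In the latter case $\operatorname{ctr}(a)$ is $w$ or one of its finitely many neighbours, and we test each.

For (4), an edge group is a Klein bottle group or $\mathbb Z^2$. The first has finite outer automorphism group. In the second case, intersect the edge group with the groups $Z_v$, where $v$ ranges over the neighbours of its white end. This finite family of cyclic subgroups contains two independent ones and is respected by $\alpha$. That leaves finitely many computable possibilities.

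Conditions (L1)–(L3) can be verified on a splitting with fibred vertex and edge groups. Condition (L2) says that the fibres at representatives of the $F$-orbits of white vertices form a malnormal family in $F$, and (L3) is a finite check. So a search finds the tree, provided that it exists.

*Existence.* Form a graph $\Delta$ from $\Gamma_{\rm fix}$ by adding a loop $x_E$ at the initial vertex of each linear edge $E$. Rewrite Nielsen paths as paths in $\Delta$, replacing $Ew_E^j\bar E$ by $x_E^j$. For each linear $E$, attach an annulus from $x_E$ to $w_E$, with transverse arc $E$. The resulting space collapses onto $\Gamma$, and $f$ becomes a map that fixes $\Delta$ and twists the annuli. So $G_0$ acts on a tree in which $F$ has infinite cyclic edge stabilisers, and the vertex stabilisers are $F_v\times\langle t_v\rangle$ with $\chi(t_v)=m$.

For a maximal cyclic subgroup $C\leq F$, the edges whose $F$-stabiliser lies in $C$ form a subtree. Take these subtrees, when nonempty, as white vertices. Take the vertices lying in at least two of them as black vertices. The incidence graph is a tree. For black $v$ the group $F_v$ is non-abelian, so $t_v$ is unique. The stabiliser of the white vertex of $C$ is $C\times\langle t_v\rangle$, for any neighbour $v$.

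Fold two edges at a white vertex together whenever their black ends have the same $t_v$, and then delete the white leaves. Each new black stabiliser contains and centralises the corresponding $t_v$. So it is the product of its fibre with $\langle t_v\rangle$. That fibre is finitely generated, being a vertex group of a finite cyclic splitting of $F$. Distinct elements $t_v,t_w$ of $C\times\langle t_v\rangle$ have the same $\chi$-value, so they have no common nontrivial power. Thus (L1)–(L3) hold for $G_0$.

This tree is determined by $G_0$, so $G$ acts on it by conjugation. The stabilisers grow by finite index and keep their fibres, so (L1)–(L3) hold for $G$. ∎

## 4. The Whitehead problem with unknown exponents

An *affine set* is a finite union of cosets of subgroups of $\mathbb Z^N$. By integer linear algebra, affine sets are effectively closed under finite unions, products, intersections and sums, and under images and preimages by integral affine maps.

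A *system* over a pair of groups $(G,G')$ is a finite directed graph, whose vertices we call *nodes* and whose edges we call *arrows*. Each arrow $e$ has labels $h_e,a_e\in G$ and $h'_e,a'_e\in G'$. A *solution* consists of an isomorphism $\alpha:G\to G'$, an element $g_x\in G'$ for each node, and an integer $n_e$ for each arrow, such that for every arrow $e:x\to y$,

$$\alpha(a_e)=g_y\,a'_e\,g_y^{-1},\qquad \alpha(h_e)=g_x\,h'_e\,(a'_e)^{n_e}\,g_y^{-1}.\tag{4.1}$$

An arrow is *plain* if $a_e=a'_e=1$, and a *hinge* otherwise. For fibred groups we require $\alpha$ to be admissible, and we define the *record* of a solution to be the integer vector

$$\bigl((n_e)_e,\ (\psi'(g_x))_x\bigr).$$

**Theorem 4.1.** *For a system over polynomial fibred groups, the set of records of solutions is a computable affine set.*

A node with plain loops expresses that $\alpha$ sends one tuple to a conjugate of another. So Theorem 4.1 contains Theorem C for polynomial groups.

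By (Q3) we may assume that $G$ and $G'$ have the same degree. We argue by induction on this degree.

### 4.1 Normal form

For fixed $u\in G$ and $u'\in G'$, the substitution $g_y=\alpha(u)^{-1}\tilde g_yu'$ turns a system into another system, and translates the record by a known vector. A plain arrow $x\to y$ with $x\neq y$ says that $g_y=\alpha(h_e)^{-1}g_xh'_e$. We can therefore contract it.

Each hinge $e:x\to y$ implies the two conditions

$$\alpha(a_e)=g_ya'_eg_y^{-1},\qquad \alpha(h_ea_eh_e^{-1})=g_x\,(h'_ea'_eh_e'^{-1})\,g_x^{-1}.\tag{4.2}$$

We can add these as plain loops.

A system is in *normal form* if all plain arrows are loops and the loops (4.2) are present. The plain loops at $x$ then say that $\alpha(S_x)=g_xS'_xg_x^{-1}$ for certain tuples $S_x,S'_x$.

### 4.2 Degree zero

**Lemma 4.2.** *Let $V,V'$ be finitely generated virtually free groups, and let $\xi:V'\to\mathbb Z/m$ be a homomorphism. Define the residue of a solution of a system over $(V,V')$ to be $(\xi\alpha,(\xi(g_x))_x)$. For each of the finitely many possible residues, the vectors $(n_e)$ of solutions with that residue form a computable affine set.*

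*Proof.* If $a'_e$ has finite order, treat each value of $n_e$ modulo that order separately. The arrow then becomes a plain arrow and a plain loop. So assume that $a'_e$ has infinite order for every hinge.

Define the *relaxed system* by replacing each hinge by its two loops (4.2). After contracting plain arrows, (Q1) decides whether it has a solution. Suppose that it does, and find one.

Let $A$ be the set of solutions of the relaxed system over $(V,V)$ that has the unprimed labels on both sides. For $\sigma=(\alpha,(g_x))$ and $\tau=(\beta,(b_x))\in A$, put

$$\sigma\tau=\bigl(\alpha\beta,\ (\alpha(b_x)g_x)_x\bigr).$$

This makes $A$ a group, acting simply transitively on the relaxed solutions over $(V,V')$. After contraction, $A$ maps onto the group of automorphisms preserving the conjugacy classes of the tuples $S_x$. The kernel is the product of their centralisers. So (Q1) gives generators of $A$.

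For a hinge $e:x\to y$, define

$$D_e(\sigma)=h_e'^{-1}g_x^{-1}\alpha(h_e)g_y.$$

By (4.2) this element centralises $a'_e$. The hinge equation says that $D_e(\sigma)=(a'_e)^{n_e}$. Define $D_e(\tau)\in C_V(a_e)$ in the same way. Direct substitution gives

$$D_e(\sigma\tau)=D_e(\sigma)\cdot g_y^{-1}\,\alpha(D_e(\tau))\,g_y.\tag{4.3}$$

Apply (4.3) within $A$. It shows that the elements $\tau$ with $D_e(\tau)\in\langle a_e\rangle$ for all hinges form a subgroup $A_0$, on which the exponents define a homomorphism $\nu$ to a free abelian group. It also shows that the coset $\tau A_0$ is determined by the cosets $D_e(\tau)\langle a_e\rangle$. Since $\langle a_e\rangle$ has finite index in its centraliser, $A_0$ has finite index in $A$.

Let $A_1\leq A_0$ consist of those $(\beta,(b_x))$ for which $\beta$ acts trivially on $H_1(V;\mathbb Z/m)$ and every $b_x$ vanishes there. This subgroup has finite index in $A$ and decidable membership. So we can compute coset representatives and Schreier generators for it.

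The relaxed solutions are thus a known finite union of sets $\sigma A_1$, and the residue is constant on each. By (4.3), either no member of $\sigma A_1$ satisfies the hinge equations, or all do. In the latter case their exponent vectors form a known coset of $\nu(A_1)$. ∎

Now let $G,G'$ have degree $0$ and non-abelian fibres. Their centres are infinite cyclic, generated by $z,z'$, and we take $m=\chi'(z')>0$. The quotients $V=G/\langle z\rangle$ and $V'=G'/\langle z'\rangle$ are virtually free. Let $\xi:V'\to\mathbb Z/m$ be induced by $\chi'$. The map $g\mapsto(\bar g,\chi'(g))$ identifies $G'$ with

$$\{(v,j)\in V'\times\mathbb Z:\ \xi(v)\equiv j \bmod m\}.$$

An isomorphism $G\to G'$ is therefore a pair $(\bar\alpha,\theta)$. Here $\bar\alpha:V\to V'$ is an isomorphism, and $\theta\in\mathrm{Hom}(G,\mathbb Z)$ satisfies $\theta(z)=\pm m$ and $\theta(g)\equiv\xi\bar\alpha(\bar g)\bmod m$. It is graded exactly when $\theta=\chi$.

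Write $g_x=(\bar g_x,j_x)$. Equations (4.1) split into a system over $(V,V')$ and the linear equations

$$\theta(a_e)=\chi'(a'_e),\qquad \theta(h_e)=j_x+\chi'(h'_e)+n_e\chi'(a'_e)-j_y.$$

The two parts interact only through the $n_e$ and the residue, which imposes congruences on $\theta$ and the $j_x$. Lemma 4.2 now gives Theorem 4.1 in this case.

The remaining groups of degree $0$ are $\mathbb Z$, $\mathbb Z^2$ and the Klein bottle group. For $\mathbb Z$ and the Klein bottle group there are finitely many $\alpha$ up to conjugation. Conjugating $\alpha$ by $g$ replaces each $g_x$ by $gg_x$, so we may fix $\alpha$. Fix also the parities of the $n_e$, and the cosets of the $g_x$ modulo an abelian subgroup of index at most two. The equations are then linear.

For $\mathbb Z^2$ the equations are $\alpha(a_e)=a'_e$, $\alpha(h_e)=h'_e+n_ea'_e$ and $\psi'\alpha=\psi$. If they are consistent and constrain $\alpha$ at all, they prescribe the image of a nonzero vector or covector. The matrices in $\mathrm{GL}_2(\mathbb Z)$ satisfying one such condition form at most two families $M_0+jM_1$ with $j\in\mathbb Z$. Again the equations become linear. This completes degree $0$.

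### 4.3 The inductive step

Let $G,G'$ have degree $d\geq1$, with trees $T,T'$ from Proposition 3.1. Membership in edge groups is decidable, so we can compute geodesics, translation lengths and axes.

Put the system in normal form. Corresponding entries of $S_x$ and $S'_x$ must be both trivial, both nontrivial elliptic, or both hyperbolic. Corresponding pairs must both commute or both fail to commute. Otherwise there is no solution. Delete the trivial entries. A node whose tuple is now empty meets no hinge, so its unknown is free, and we set it aside.

**Step 1: anchoring the nodes.** For each node we choose a vertex $p_x\in T$ and finitely many candidates $p'_x\in T'$. Given a choice of candidates, a solution is *anchored* if

$$\hat\alpha(p_x)=g_xp'_x\quad\text{for all }x.\tag{4.4}$$

There are three cases.

(i) Some entry $s$ of $S_x$ is elliptic. Put $p_x=\operatorname{ctr}(s)$ and $p'_x=\operatorname{ctr}(s')$. Every solution satisfies (4.4) at $x$.

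(ii) All entries are hyperbolic, and two entries $s_1,s_2$ do not commute. Their axes share no ray, since otherwise their commutator would fix a ray. Let $p_x$ be the first point of the projection of the axis of $s_2$ to the oriented axis of $s_1$. Define $p'_x$ in the same way. Again every solution satisfies (4.4) at $x$.

(iii) All entries are hyperbolic and commute. They have a common axis and act faithfully on it, so they generate a cyclic group. Let $z\neq1$ be a common power of the entries of $S'_x$, and replace $g_x$ by $g_xz$. The plain loops remain satisfied. If a hinge ends at $x$, then $z=(a'_e)^j$ for some $j$, and we compensate by adding $j$ to $n_e$. If a hinge starts at $x$, then $z=(h'_ea'_eh_e'^{-1})^j$ for some $j$, and we subtract $j$ from $n_e$.

This operation permutes the solutions and translates records by a fixed computable vector. Choose any vertex $p_x$ on the axis of $S_x$. Let $p'_x$ range over a fundamental segment for $z$ on the axis of $S'_x$. A power of the operation then achieves (4.4) at $x$ for some candidate.

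Let $\Lambda$ be the subgroup generated by the vectors from (iii). The set of records is $\Lambda$-invariant, and every record is congruent modulo $\Lambda$ to the record of an anchored solution. So we may fix the $p'_x$. It suffices to compute an affine set of records of solutions that contains the records of all anchored solutions.

**Step 2: hyperbolic hinges.** Let $e:x\to y$ be a hinge with $a_e$ hyperbolic. For an anchored solution, $g_y^{-1}\hat\alpha$ sends the oriented axis of $a_e$ to that of $a'_e$. By (4.1) and (4.4), it sends

$$p_y\longmapsto p'_y,\qquad h_e^{-1}p_x\longmapsto(a'_e)^{-n_e}h_e'^{-1}p'_x.$$

Let $D$ be the signed distance from the projection of $p_y$ to the projection of $h_e^{-1}p_x$ on the axis of $a_e$. Define $D'$ from the primed data. Then

$$D=D'-n_e\,\ell(a'_e),$$

where $\ell$ denotes translation length. This determines $n_e$. If it is not an integer, there is no anchored solution. Otherwise fix this value, and replace the hinge by the plain arrow with labels $h_e$ and $h'_e(a'_e)^{n_e}$. We keep the loops (4.2), and we do not contract the new arrow.

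**Step 3: elliptic hinges.** Replace each remaining hinge $e:x\to y$ by three arrows $x\to x_1\to y_1\to y$. The first is plain, with labels $h_e,h'_e$. The second is a hinge, with labels $a_e,a'_e$ and $h=h'=1$. The third is plain, with trivial labels. The new system is equivalent to the old one, with $g_{y_1}=g_y$ and $g_{x_1}=g_y(a'_e)^{-n_e}$.

Anchor both new nodes at $\operatorname{ctr}(a_e)$ and $\operatorname{ctr}(a'_e)$. Condition (4.4) holds there automatically. Every hinge now has $h=h'=1$, and joins two nodes with the same anchors, which are fixed by its labels.

**Step 4: passing to graphs of groups.** Write $\alpha$ as in (2.2). There are finitely many identifications of the quotient graphs. By Proposition 3.1(4), we may also take the $\beta_\varepsilon$ from finite lists. Fix these choices. We discard those for which some $p_x$ and $p'_x$ lie over different vertices.

Write $p_x=\pi_xG_{v(x)}$ and $p'_x=\pi'_xG'_{v(x)}$, using the same paths at the two ends of each hinge. Condition (4.4) says that

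$$g_x=b\,\beta(\pi_x)\,\gamma_x\,\pi_x'^{-1}\quad\text{for some }\gamma_x\in G'_{v(x)}.\tag{4.5}$$

Substitute this in (4.1). The path $b$ cancels. Each hinge becomes a hinge over a single pair $(G_v,G'_v)$, with unknowns $\gamma_x$. Each plain arrow becomes an equation

$$\beta(h)=\gamma_x\,h'\,\gamma_y^{-1},\tag{4.6}$$

where $h=\pi_x^{-1}h_e\pi_y$ and $h'=\pi_x'^{-1}h'_e\pi'_y$ are known paths.

**Step 5: cutting the paths.** Write $h$ and $h'$ in reduced form. Equation (4.6) is impossible unless they cross the same sequence of edges, so let

$$h=u_0\varepsilon_1u_1\cdots\varepsilon_lu_l,\qquad h'=u'_0\varepsilon_1u'_1\cdots\varepsilon_lu'_l.$$

By the normal form theorem, two reduced expressions represent the same path exactly when they differ by sliding an edge-group element across each edge. Apply this to $\gamma_x^{-1}\beta(h)\gamma_y$ and $h'$. Put $s_0=\gamma_x$ and $r_{l+1}=\gamma_y$. Then (4.6) holds if and only if there are $z_j\in G'_{\varepsilon_j}$ and vertex-group elements $r_j,s_j$, for $1\leq j\leq l$, such that

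$$\beta(u_j)=s_j\,u'_j\,r_{j+1}^{-1}\qquad(0\leq j\leq l),\tag{4.7}$$

$$1=r_j\,\iota'_{\varepsilon_j}(z_j)\,c_{\varepsilon_j}^{-1},\qquad 1=s_j\,\iota'_{\bar\varepsilon_j}(z_j)\,c_{\bar\varepsilon_j}^{-1}\qquad(1\leq j\leq l).\tag{4.8}$$

Regard each of $\gamma_x,c_\varepsilon,r_j,s_j$ as the unknown at a node of a system over the relevant pair $(G_v,G'_v)$. Equations (4.7) are plain arrows. Equations (2.1), imposed on generators of the edge groups, are plain loops.

It remains to express (4.8). Each edge group has an abelian subgroup $\langle b_1,b_2\rangle$ of index at most two, where $b_1$ may be trivial. Write $z_j=w\,b_1^{m_1}b_2^{m_2}$, and treat each coset representative $w$ separately. With $\varepsilon=\varepsilon_j$ and one more unknown $q$, the first equation of (4.8) becomes

$$1=r_j\,\iota'_\varepsilon(w)\,\iota'_\varepsilon(b_1)^{m_1}q^{-1},\qquad 1=q\,\iota'_\varepsilon(b_2)^{m_2}c_\varepsilon^{-1}.$$

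These are arrows of the form (4.1), with $h=1$, $a'=\iota'_\varepsilon(b_i)$ and $a=\iota_\varepsilon(\beta_\varepsilon^{-1}b_i)$. The conditions that (4.1) imposes on $\beta_v(a)$ already follow from (2.1), because $b_1$ and $b_2$ commute. Treat the second equation of (4.8) in the same way.

We now have one system over each pair $(G_v,G'_v)$. The only conditions linking them are:

- equality of the two copies of each exponent $m_1,m_2$;
- the admissibility equations (2.3).

These are linear conditions on the records. The vertex groups have degree less than $d$, so by induction the compatible tuples of records form a computable affine set.

Every compatible tuple of solutions, together with any path $b$, gives a solution of our system through (2.2) and (4.5). Every anchored solution arises in this way, for one of the finitely many choices made. By (4.5), $\psi'(g_x)$ is an affine function of the records at the vertices and of $\psi'(b)$. The latter ranges over a known coset of $\psi'(G')$. We obtain the affine set required in Step 1. This proves Theorem 4.1. ∎

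## 5. Rigidity by linear programming

We use some standard facts about torsion-free relatively hyperbolic groups. Every nontrivial element lies in a unique maximal elementary subgroup, and that subgroup is malnormal. In particular, abelian subgroups are elementary, and a subgroup is elementary if every pair of its generators generates an elementary subgroup. Every non-elementary subgroup contains a loxodromic element. We call a tuple *elementary* if it generates an elementary subgroup.

**Lemma 5.1.** *A subgroup of a torsion-free relatively hyperbolic group that is isomorphic to a polynomial fibred group is elementary.*

*Proof.* In degree $0$ the subgroup has nontrivial centre, so malnormality applies. In positive degree, use the tree of Proposition 3.1. By induction its vertex stabilisers are elementary. Its edge stabilisers are nontrivial, so all vertex stabilisers lie in one maximal elementary subgroup $E$. The whole subgroup then normalises $E$, and so lies in $E$. ∎

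By (Q5), a polynomial fibred group is therefore not isomorphic to a non-polynomial one. **From now on, $G$ and $G'$ are not polynomial.**

We only use peripheral structures whose members are polynomial fibred subgroups or infinite cyclic groups. By Lemma 5.1, all such structures have the same elementary subgroups, and isomorphisms $G\to G'$ preserve elementary subgroups.

### 5.1 The cusped graph

Let $X$ be the cusped graph of Groves and Manning [GM, §3]. It is obtained from a Cayley graph of $G$ by attaching a combinatorial horoball to each peripheral coset. It is locally finite, and its balls are computable. The group $G$ acts freely on its vertices, with finitely many orbits at each depth. Combinatorial horoballs are hyperbolic with a universal constant. The graph $X$ is hyperbolic exactly when $G$ is hyperbolic relative to the given family.

Hyperbolicity of $X$ can be certified, with an explicit constant. Indeed, $X$ becomes simply connected after filling all loops up to a length computable from a presentation of $G$. By Gromov's local-to-global theorem, in the explicit form of [Cou, Appendix A], it suffices to find $\delta$ such that all balls of a specified radius are $\delta$-hyperbolic. Balls centred sufficiently deep lie in horoballs, and the other balls centred at vertices fall into finitely many computable orbits. So (Q4), (Q5) and a search produce a peripheral structure and a hyperbolicity constant.

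The next lemma is a quantitative form of Paulin's commutator argument [Pau].

**Lemma 5.2.** *One can compute $K$ such that, for every non-elementary pair $g,h\in G$ and all $x,y\in X$,*

$$d(x,y)\leq20\max\{d(x,gx),d(x,hx),d(y,gy),d(y,hy)\}+K.\tag{5.1}$$

*For an action of a subgroup of $G$ on an $\mathbb R$-tree with elementary arc stabilisers, (5.1) holds with $K=0$.*

*Proof.* Put $c_1=[g,h]$, $c_2=gc_1g^{-1}$ and $c_3=hc_1h^{-1}$. Then $c_1\neq1$, and by malnormality $(c_1,c_2,c_3)$ is non-elementary.

Let $r$ be the maximum in (5.1). Suppose that $d(x,y)>20r+2C$, where $C$ is a sufficiently large computable multiple of the hyperbolicity constant. By thinness of quadrilaterals, $g$ and $h$ act on $[x,y]$, away from its ends, as translations of length at most $r$, up to an error proportional to that constant. Each $c_i$ is a word of length at most six in $g,h$ with zero exponent sums. So it moves each point of $I$ by at most $C$, where $I$ is obtained from $[x,y]$ by removing length $10r+C$ at each end.

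In an $\mathbb R$-tree we have $C=0$. The $c_i$ then fix the arc $I$, which is a contradiction.

In $X$, no vertex of $I$ has depth greater than $C$, since otherwise all the $c_i$ would preserve its horoball. So the quadruples $(p,c_1p,c_2p,c_3p)$, for vertices $p$ of $I$, lie in a computable number $N$ of $G$-orbits. Suppose that $I$ has more than $N$ vertices. Then a nontrivial element carries one such quadruple to another. As the action on vertices is free, this element commutes with every $c_i$. The triple is then elementary, a contradiction. This bounds the length of $I$. ∎

Enlarge $K$ so that $X$ satisfies the four-point hyperbolicity inequality with additive error $K$. By the standard estimate for stable translation length [CDP, Chapters 9–10], we may also assume that

$$d(x,g^2x)\leq d(x,gx)+\inf_y d(y,gy)+K\qquad(g\in G,\ x\in X).\tag{5.2}$$

A parabolic element moves some deep vertex by at most $1$. The following questions are now decidable.

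- *Is a nontrivial element $g$ parabolic?* Search for a conjugate of $g$ in a peripheral subgroup. In parallel, search for $j$ with $d(1,g^{2j})>d(1,g^j)+K+1$. Such a $j$ exists exactly when $g$ is loxodromic.
- *Is a pair elementary?* It is elementary exactly when it commutes or is conjugate into a peripheral subgroup. It is non-elementary exactly when it does not commute and generates a group containing a loxodromic element. Both conditions are semi-decidable. This also decides membership in a peripheral subgroup.
- *Is a tuple $S$ conjugate to a given non-elementary tuple $S'$?* If $gSg^{-1}=S'$, then $S'$ moves the vertices $1$ and $g$ by known amounts. So (5.1) bounds $d(1,g)$.

### 5.2 Certificates of rigidity

Let $R\leq G$ be a non-elementary subgroup with finite generating set $S$. Let $\mathcal Q$ be a finite family of subgroups of $R$, each given by finitely many words in $S$. We call $(R,\mathcal Q)$ *rigid* if every action of $R$ on an $\mathbb R$-tree relative to $\mathcal Q$, with elementary arc stabilisers, has a global fixed point.

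Let $W$ consist of the given generators of the members of $\mathcal Q$, and the products of two generators of the same member. By Serre's lemma, an action on an $\mathbb R$-tree is relative to $\mathcal Q$ exactly when every element of $W$ is elliptic.

**Proposition 5.3.**

1. *There is a procedure that halts exactly when $(R,\mathcal Q)$ is rigid.*
2. *Suppose that $(R,\mathcal Q)$ is rigid. Given $G'$, its cusped graph $X'$ and an integer $M\geq0$, one can compute a finite set of maps $S\to G'$ with the following property. If $\alpha:G\to G'$ is an isomorphism and every $\alpha(w)$, $w\in W$, moves some point of $X'$ by at most $M$, then a conjugate of $\alpha|_S$ belongs to the set.*

*Proof.* Let $\Omega$ be the set built from a free orbit $Ro$ by repeatedly adjoining a formal symbol $\operatorname{mid}(x,y)$ for every ordered pair. It is a computable countable set on which $R$ acts freely. For $\eta\geq0$, let $\mathcal L(\eta)$ be the following list of conditions on real unknowns $d(x,y)$, where $x,y\in\Omega$.

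- **(a)** $d$ is an $R$-invariant pseudometric, and $\operatorname{mid}(x,y)$ is at distance $d(x,y)/2$ from both $x$ and $y$.
- **(b)** $d(x,y)+d(p,q)\leq\max\{d(x,p)+d(y,q),\ d(x,q)+d(y,p)\}+\eta$ for all $x,y,p,q$.
- **(c)** $\max_{s\in S}d(o,so)\leq1$, and $\max_{s\in S}d(x,sx)\geq\frac12$ for all $x$.
- **(d)** $d(o,w^2o)\leq d(o,wo)+\eta$ for all $w\in W$.
- **(e)** Inequality (5.1) holds with $\eta$ in place of $K$, for all $x,y$ and all non-elementary pairs in $R$.

This list can be enumerated. For rational $\eta$, any finite part is a Boolean combination of rational linear inequalities, so its satisfiability is decidable.

Suppose that $R$ acts isometrically on a geodesic space, and that

$$\lambda=\inf_x\max_{s\in S}d(x,sx)$$

is positive. Send $o$ to a point moved at most $2\lambda$ by $S$. Extend this equivariantly to $\Omega$ by choosing midpoints. Pull back the metric and divide it by $2\lambda$. The result satisfies (a) and (c). We call it the *normalised pseudometric* of the action.

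*Claim: $\mathcal L(0)$ is satisfiable if and only if $(R,\mathcal Q)$ is not rigid.*

An action witnessing non-rigidity has $\lambda>0$. Its normalised pseudometric satisfies (b) and (d) with $\eta=0$, and it satisfies (e) by Lemma 5.2.

Conversely, take a solution of $\mathcal L(0)$, identify points at distance zero, and complete. Iterated midpoints give geodesics between points of $\Omega$, so the completion is connected. It is $0$-hyperbolic by (b), and hence is an $\mathbb R$-tree. Conditions (c) and (e) extend to it by continuity. By (c) there is no global fixed point. By (d) every element of $W$ is elliptic. By (e), any two elements fixing a nondegenerate arc form an elementary pair, so arc stabilisers are elementary. This proves the claim.

For $j=1,2,\dots$, test whether the first $j$ conditions of $\mathcal L(1/j)$ are satisfiable. Halt if they are not. If the procedure halts, then $\mathcal L(0)$ is unsatisfiable. Suppose that it never halts. Each unknown $d(x,y)$ is bounded by finitely many of the conditions in (a) and (c). So a diagonal subsequence of the partial solutions converges to a solution of $\mathcal L(0)$. This proves (1).

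For (2), let $j$ be the stage at which the procedure halts, and let $R$ act on $X'$ through $\alpha$. Let $K$ be the constant for $X'$. If $\lambda>0$, then (5.1) and (5.2) show that the normalised pseudometric satisfies $\mathcal L((K+M)/2\lambda)$. Hence $\lambda\leq j(K+M)/2$.

So some vertex is moved at most $D=j(K+M)/2+2$ by every element of $\alpha(S)$. Its depth is at most $D$, because $\alpha(R)$ is not parabolic. After conjugating $\alpha$, this vertex belongs to a computable finite set. Since $X'$ is locally finite and $G'$ acts freely on vertices, there are finitely many computable possibilities for each $\alpha(s)$. ∎

The maps listed in (2) need not all extend to homomorphisms. This will cause no difficulty.

## 6. Proof of Theorem C

It remains to treat non-polynomial $G$ and $G'$. Tuples of trivial elements are checked directly, so we assume that the groups $H_i=\langle S_i\rangle$ and $\langle S'_i\rangle$ are nontrivial. We may also assume that $S_i$ is elementary exactly when $S'_i$ is.

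### 6.1 Rigid decompositions

A *rigid decomposition* of $(G;S_1,\dots,S_k)$ is a splitting of $G$ as a finite bipartite graph of groups, with finitely generated vertex groups and nontrivial finitely generated edge groups. Each $S_i$ is assigned to a vertex and conjugated into its group. We require the following.

- **(R1)** Each white vertex group $P_w$ is a polynomial fibred subgroup or is infinite cyclic, and $G$ is hyperbolic relative to the family $(P_w)$.
- **(R2)** Elementary tuples are assigned to white vertices. A white vertex with cyclic group either has a tuple assigned to it, or has valence at least two in the Bass–Serre tree.
- **(R3)** Each black vertex group $R_v$ is non-elementary, and $(R_v,\mathcal Q_v)$ is rigid. Here $\mathcal Q_v$ consists of the incident edge groups and the $H_i$ assigned to $v$.

Edge groups and black vertex groups need not be fibred. We will use only their generators.

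**Proposition 6.1.** *A rigid decomposition exists and can be computed. The conjugacy classes of its white vertex groups depend only on the abstract group $G$ and the conjugacy classes of the $H_i$.*

*Proof. Existence.* By Lemma 2.1, $G$ does not split over the trivial group, so it is one-ended. Take $\mathcal P$ from (Q5), put $\mathcal H=\{H_i\}$, and let $J$ be the tree of (Q6).

No black vertex $v$ of $J$ is of surface type. Indeed, $F$ is non-elementary by malnormality, so it fixes no edge. If the edge groups at $v$ are cyclic, then $G_v$ is fibred, either by Lemma 2.1 or because $J$ is a point. But a non-cyclic hyperbolic surface group has no finitely generated normal subgroup with quotient $\mathbb Z$. So every black stabiliser is elliptic in all elementary splittings relative to $\mathcal P\cup\mathcal H$.

Let $E$ be a maximal elementary subgroup that is non-cyclic or contains a conjugate of some $H_i$. Then $E$ is elliptic in $J$. If it is not a white stabiliser, it fixes a unique black vertex. In that case attach a white leaf there, with vertex and edge stabiliser $E$. Do this for all such $E$.

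The resulting splitting satisfies (R2). It satisfies (R1), because maximal loxodromic cyclic subgroups can be added to a peripheral structure [Osi].

Every nontrivial intersection of a black stabiliser with a conjugate of a member of $\mathcal P$ is now an incident edge stabiliser. If $(R_v,\mathcal Q_v)$ were not rigid, (Q7) would therefore give a nontrivial elementary splitting of $R_v$ relative to $\mathcal Q_v$. Refining at $v$ would give an elementary splitting of $G$ relative to $\mathcal P\cup\mathcal H$ in which $R_v$ is not elliptic. This is impossible, so (R3) holds.

*Computation.* Enumerate splittings by Lemma 2.2, together with conjugations of the tuples into vertex groups. Condition (R1) is semi-decidable by (Q4) and §5.1. Condition (R2) is then decidable, and (R3) is semi-decidable by Proposition 5.3. Run all these checks in parallel.

*Invariance.* Let $T$ be the tree of any rigid decomposition. It is an elementary splitting relative to $\mathcal P\cup\mathcal H$, so the black stabilisers of $J$ are elliptic in $T$. So are the white stabilisers of $J$, since each is conjugate to a member of $\mathcal P$ or is virtually contained in a black stabiliser. Hence there is an equivariant map $J\to T$.

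We claim that every white stabiliser $P$ of $T$ is elliptic in $J$. This is clear if $P$ is non-cyclic or contains a conjugate of some $H_i$. Otherwise its vertex is not a leaf, by (R2). Every edge at a black vertex has infinite orbit under that vertex's stabiliser. So deleting the leaves of $T$ gives a cocompact tree without leaves, which is minimal. An edge at the vertex of $P$ is therefore covered by the image of an edge of $J$. Thus the cyclic group $P$ contains a nontrivial edge stabiliser of $J$, and the claim follows.

By (R3), the black stabilisers of $T$ are now elliptic in $J$. A non-elementary subgroup fixes at most one vertex in either tree. So $T$ and $J$ have the same black stabilisers.

Finally, the white stabilisers of $T$ are exactly the maximal elementary subgroups that are non-cyclic, or contain a conjugate of some $H_i$, or meet two black stabilisers nontrivially. This follows from (R1), (R2), and the fact that an element fixing two black vertices fixes a white vertex between them. The description does not depend on $T$ or on $\chi$. ∎

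### 6.2 Recognising isomorphisms

**Lemma 6.2.** *One can decide whether a given homomorphism $\alpha:G\to G'$ is an isomorphism.*

*Proof.* Search in parallel for an inverse, a nontrivial element of the kernel, and a proper fibred subgroup of $G'$ containing $\alpha(G)$. To see that one search succeeds, it suffices to show that $H=\alpha(G)$ is fibred in $G'$ when $\alpha$ is injective.

In that case $H$ is not free, so $\chi'(H)\neq0$. It has a finite two-dimensional classifying space of Euler characteristic zero. Consider the infinite cyclic cover corresponding to the free group $H\cap F'$. Its rational homology groups are finitely generated $\mathbb Q[t^{\pm1}]$-modules. Since $H_0$ is torsion and $H_2=0$, the Euler characteristic forces $H_1$ to be torsion. So $H_1$ is finite-dimensional over $\mathbb Q$, and $H\cap F'$ has finite rank. ∎

### 6.3 The algorithm

Compute rigid decompositions $\mathbb G$ and $\mathbb G'$ of the two inputs. Use the white groups of $\mathbb G'$ to define $X'$. Call an admissible isomorphism *good* if it sends each $S_i$ to a conjugate of $S'_i$.

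By Proposition 6.1, a good isomorphism induces a bijection $w\mapsto w'$ of white vertices. This bijection respects the assignment of elementary tuples. In particular, a good isomorphism sends elements of edge groups to parabolic elements. It also sends each given element of an $H_i$ to a conjugate of a known element. So we can compute a bound $M$ for Proposition 5.3(2). For each black vertex $v$, we obtain a finite list of maps $f_v$ from the generators of $R_v$ to $G'$. The list contains a conjugate of the restriction of every good isomorphism.

Orient the edges of $\mathbb G$ from black to white. Evaluate $f_v$ on edge generators and assigned tuples using fixed words. For each bijection $w\mapsto w'$ respecting the assignments, and each choice of the $f_v$, perform the following steps.

**Step 1.** Check that $\psi'f_v=\psi$ on generators. Check that $f_v(S_i)$ is conjugate to $S'_i$ for each tuple assigned to $v$. For each edge $\varepsilon$ from $v$ to $w$, check that the images under $f_v$ of its generators are not all trivial and lie in a conjugate $k_\varepsilon P'_{w'}k_\varepsilon^{-1}$, and find $k_\varepsilon$. These checks are effective by §5.1. Discard the choice if one fails.

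**Step 2.** Decide whether there are admissible isomorphisms $\alpha_w:P_w\to P'_{w'}$, and elements $c_\varepsilon\in P'_{w'}$ for the edges ending at $w$, such that:

- $\alpha_w(S_i)$ is conjugate to $S'_i$ in $P'_{w'}$ for each tuple assigned to $w$;
- for each edge $\varepsilon$ from $v$ to $w$ and each generator $u$ of its group,

$$\alpha_w(\iota_{\bar\varepsilon}u)=c_\varepsilon k_\varepsilon^{-1}\,f_v(\iota_\varepsilon u)\,k_\varepsilon c_\varepsilon^{-1};\tag{6.1}$$

- the integers $\psi'(k_\varepsilon)-\psi'(c_\varepsilon)-\psi(\varepsilon)$ have signed sum zero around every cycle.

The first two conditions form one system over each pair $(P_w,P'_{w'})$. The third is a linear condition on the records. So Theorem 4.1 decides this question. For cyclic white groups, which need not be fibred, there are at most two isomorphisms and the unknown conjugators are unconstrained. If there is a solution, find one by search. Otherwise discard the choice.

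**Step 3.** Define $\rho$ on the generators of the fundamental groupoid of $\mathbb G$ by the maps $f_v$, the maps $\alpha_w$, and $\rho(\varepsilon)=k_\varepsilon c_\varepsilon^{-1}$. This groupoid is finitely presented, because $G$ is. So we can check whether $\rho$ defines a homomorphism to $G'$. If it does, use Lemma 6.2 to check whether its restriction to $G$ is an isomorphism.

Answer *yes* if some choice passes Step 3, and *no* otherwise. The algorithm terminates.

### 6.4 Correctness

An isomorphism found in Step 3 is good, by the conditions in Steps 1 and 2.

Conversely, suppose that there is a good isomorphism. Extend it to a homomorphism $\rho^0$ from the groupoid to $G'$. Given elements $b_x\in G'$ indexed by the vertices, we may replace $\rho^0(\pi)$ by $b_x^{-1}\rho^0(\pi)b_y$ for each path $\pi$ from $x$ to $y$. This changes the isomorphism only by an inner automorphism. So we may assume that $\rho^0$ agrees with a listed $f_v$ at each black vertex, and restricts to an isomorphism $\alpha^0_w:P_w\to P'_{w'}$ at each white vertex.

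This choice passes Step 1. The edge groups are nontrivial and $P'_{w'}$ is malnormal, so

$$\rho^0(\varepsilon)=k_\varepsilon(c^0_\varepsilon)^{-1}\quad\text{for some }c^0_\varepsilon\in P'_{w'}.$$

Malnormality also shows that $\alpha_w^0(S_i)$ is conjugate to $S'_i$ within $P'_{w'}$, for each tuple assigned to $w$. So $(\alpha^0_w,c^0_\varepsilon)$ is a solution in Step 2.

The algorithm may find a different solution $(\alpha_w,c_\varepsilon)$. Define $\theta$ to be the identity on black vertex groups and on edge groups, and put

$$\theta|_{P_w}=(\alpha_w^0)^{-1}\alpha_w,\qquad \theta(\varepsilon)=\varepsilon\cdot(\alpha_w^0)^{-1}\bigl(c^0_\varepsilon c_\varepsilon^{-1}\bigr).$$

Comparing (6.1) for the two solutions shows that $\theta$ satisfies (2.1). So $\theta$ is an automorphism of the graph of groups $\mathbb G$. By construction $\rho=\rho^0\theta$ on generators. Hence $\rho$ is a homomorphism whose restriction to $G$ is an isomorphism, and this choice passes Step 3.

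This proves Theorem C, and with it Theorems A and B. ∎
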